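\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\lc}{\lesssim}
\newcommand{\leps}{\lessapprox}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Wolff's inequality for plate decompositions]
{An elementary proof of Wolff's inequality for plate decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Garrig\'os and Seeger proved Wolff's inequality for the light cone in
$\R^{d+1}$ for large $p$, and Bourgain and Demeter later reached the optimal
range $p\ge 2(d+1)/(d-1)$. We give a short, self-contained proof in the optimal
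range and in every dimension, for both the cone and the sphere. It needs no
restriction theorem, no multilinear Kakeya inequality, no induction on the
dimension and no dyadic pigeonholing. Apart from rescaling, its only geometric
input is that two distant points lie in few common tubes.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge2$ and constants $c,c'>0$. Given $0<\delta<1$ and points
$\omega_k\in S^{d-1}$ at mutual distance at least $\sqrt\delta$, the associated
plates of the light cone are
\[
\Pi_k^{(\delta)}=\Big\{(\tau,\xi)\in\R\times\R^d:\ 1\le\tau\le2,\quad
\big|\tau-|\xi|\big|\le c\delta,\quad
\Big|\frac{\xi}{|\xi|}-\omega_k\Big|\le c'\sqrt\delta\Big\}.
\]
Write $\alpha(p)=d(\frac12-\frac1p)-\frac12$. One says that Wolff's inequality
holds for the exponent $p$ if, for every $\eps>0$,
\begin{equation}\label{Wp}
\Big\|\sum_k f_k\Big\|_p\le C_\eps\,\delta^{-\alpha(p)-\eps}
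\Big(\sum_k\|f_k\|_p^p\Big)^{1/p}
\end{equation}
for all $\delta$ and all $f_k\in L^p$ with
$\supp\widehat{f_k}\subset\Pi_k^{(\delta)}$.

The first such estimates are due to Wolff \cite{W1} for $d=2$ and to \L aba and
Wolff \cite{LW} for $d\ge3$. Garrig\'os and Seeger \cite[Theorem 1.1]{GS}
combined that method with the bilinear cone restriction theorem \cite{W2} and
obtained the range $p\ge p_d$ in Table \ref{table}. The optimal range follows
from the $\ell^2$ decoupling theorem of Bourgain and Demeter \cite{BD1}. The
purpose of this note is to prove \eqref{Wp} in the optimal range from first
principles.

\begin{table}[h]
\centering
\begin{tabular}{|c|l|l|l|}\hline
Dimension & \cite{W1}, \cite{LW} & $p_d$ in \cite{GS} & \cite{BD1}, and this note\\ \hline
$d=2$ & $p>74$ & $63+1/3$ & $p\ge6$\\ \hline
$d=3$ & $p>18$ & $15$ & $p\ge4$\\ \hline
$d=4$ & $p>8.4$ & $7.28$ & $p\ge10/3$\\ \hline
$d\ge5$ & $p>2+\frac8{d-3}$ & $2+\frac{8d}{(d-3)(d+1)}$ & $p\ge2+\frac4{d-1}$\\ \hline
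\end{tabular}
\smallskip
\caption{Exponents for which \eqref{Wp} has been proved.}\label{table}
\end{table}

\begin{theorem}\label{cone}
Let $d\ge2$ and $2+\frac4{d-1}\le p\le\infty$. Then \eqref{Wp} holds for every
$\eps>0$. In particular it holds for all $p\ge p_d$.
\end{theorem}

The spherical version concerns the sets
\[
B_k^{(\delta)}=\Big\{\xi\in\R^d:\ \big||\xi|-1\big|\le c\delta,\quad
\Big|\frac{\xi}{|\xi|}-\omega_k\Big|\le c'\sqrt\delta\Big\}.
\]
The next statement contains \cite[Theorem 1.2]{GS} and also follows from
\cite{BD1}.

\begin{theorem}\label{sphere}
In the same range of $p$, the inequality \eqref{Wp} holds for functions
$f_k\in L^p(\R^d)$ with $\supp\widehat{f_k}\subset B_k^{(\delta)}$.
\end{theorem}

For applications to local smoothing, cone multipliers, averages over curves and
Bergman projections, see \cite[\S1]{GS}.

Let us compare the argument with the existing ones. The proof of Bourgain and
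Demeter \cite{BD1,BD2} uses the multilinear Kakeya inequality \cite{BCT}, the
Bourgain--Guth reduction to multilinear estimates \cite{BG}, induction on the
dimension, and a multiscale iteration. For the parabola, which governs the case
$d=2$, there are other proofs \cite{Li,GLYZ,GMW,Du}. Oh \cite{Oh} gave a simple
proof of the $\ell^p$ inequality for paraboloids in $\R^3$ from the planar
restriction theorem; in higher dimensions his method takes higher-dimensional
cases of the restriction conjecture as input. One can also reach $p\ge p_d$ by
running the \L aba--Wolff method on the sphere, where it gives $p>2+8/(d-1)$
(see \cite{LP} and \cite[\S1]{GS}), and then passing to the cone as in
\cite{PS}. That route goes through level set estimates, wave packet
decompositions and repeated pigeonholing. The proof below treats all dimensions
at once. Its tools are Plancherel's theorem, the inequalities of H\"older and
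Young, and one application of the Riesz--Thorin theorem.

We work first with the paraboloid, at thickness $1/R$. Let $\gamma$ be the best
exponent in $\|\sum f_k\|_p^p\lc R^{\gamma+\eps}\sum\|f_k\|_p^p$, and suppose
that $\gamma>p\alpha(p)$. We consider inequalities with two terms,
\begin{equation}\label{twoterm}
\Big\|\sum_k f_k\Big\|_p^p\lc R^{\gamma-\kappa}\sum_k\|f_k\|_p^p
+R^{b}\Big(\sum_k\|f_k\|_2^2\Big)^{p/2},\qquad\kappa>0 .
\end{equation}
This is trivial for $b=0$, and for very negative $b$ it contradicts the
definition of $\gamma$. We show that one localization step lowers $b$ by a
fixed amount.

Here is the informal reason, which is not used in the proofs. Think of the
function as a sum of $M$ wave packets of height one. Packets which matter only
during a short time interval are handled, with a gain, at a smaller scale. Of
the remaining packets, only about $M^{1/2}$ pass through a relevant cube of
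side $R^{1/2}$, since two distant points determine a tube. On such a cube the
function splits into packets of scale $R^{1/2}$. If $\gamma$ is too large these
must be tall, and orthogonality leaves room for only $M^{1/2}R^{-a}$ of them,
with a fixed $a>0$. So $\log M/\log R$ drops by a fixed amount each time $R$ is
replaced by $R^{1/2}$, and this cannot continue indefinitely.

Several of these ideas are borrowed. It was Wolff's idea \cite{W1,W2,LW} to
assign each packet to a favourite smaller region, to gain there by induction on
scales, and to count the other incidences through pairs of distant points. The
counting is related to Bourgain's bush argument \cite{Bo}. The passage to cubes
of side $R^{1/2}$ is also from \cite{W1,LW}. Deriving a contradiction for the
optimal exponent along the scales $R,R^{1/2},R^{1/4},\dots$ follows \cite{BD1}.
The step from the paraboloid to the cone is the argument of Pramanik and Seeger
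\cite{PS}, as adapted in \cite{BD1}. What appears to be new is the form of the
localization in Proposition \ref{loc} and the self-improvement of
\eqref{twoterm} in Proposition \ref{step}. We prove the first in \S\ref{two},
the second in \S\ref{three}, and the two theorems in \S\ref{four}.

\medskip
\noindent{\it Notation.} The \emph{spectrum} of a function is the support of
its Fourier transform. Constants in $\lc$ and $O(\cdot)$ may depend on $d$, $p$
and other fixed parameters, but not on scales or functions. We write
$A\leps B$ when $A\le C_\eps R^\eps B$ for each $\eps>0$. From now on
\[
n=d-1,\qquad 2+\frac4n\le p<\infty,\qquad \beta=\frac{n(p-2)}4 .
\]
Thus $p\alpha(p)=2\beta-1$, and the condition on $p$ says that
$\beta\le2\beta-1$.

\section{The localization estimate}\label{two}

Points of $\R^{n}\times\R$ are written $z=(x,t)$, with dual variables
$(\xi,\eta)$. Let $R\ge1$ and $r=R^{1/2}$. An \emph{$R$-family} with constant
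$C_0\ge1$ is a collection $F=(f_u)$ of $L^p$ functions, indexed by a
$1/r$-separated set of points $u\in\R^n$ with $|u|\le C_0$, such that
\begin{equation}\label{family}
\supp\widehat{f_u}\subset\big\{(\xi,\eta):\ |\xi-u|\le C_0/r,\quad
\big|\eta-|\xi|^2\big|\le C_0/R\big\}.
\end{equation}
We put
\[
X(F)=\sum_u\|f_u\|_p^p,\qquad
Y(F)=\Big(\sum_u\|f_u\|_2^2\Big)^{p/2}\in[0,\infty].
\]
Every assertion about $R$-families is meant for each value of $C_0$. Implied
constants may depend on $C_0$, but exponents may not. The operations below
replace $C_0$ by a larger constant depending only on $C_0$ and $n$, and we do
not record this.

Choose $\Phi\in C_0^\infty(\R^{n+1})$ equal to $1$ on the ball of radius
$4C_0^2$ about the origin, and let $P_u$ be the operator with Fourier
multiplier
\[
\Phi\big(r(\xi-u),\ R(\eta-2u\cdot\xi+|u|^2)\big).
\]
Since $\eta-2u\cdot\xi+|u|^2=\eta-|\xi|^2+|\xi-u|^2$, we have $P_uf_u=f_u$, and
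every $P_uh$ satisfies \eqref{family} with a larger constant. The convolution
kernel of $P_u$ is $O(r^{-n-2}w_u)$, where
\[
w_u(z)=(1+|A_uz|)^{-n-2},\qquad A_u(x,t)=\Big(\frac{x+2tu}{r},\frac tR\Big).
\]
The weight $w_u$ is even and is adapted to a tube of width $r$ and length $R$.
As $\det A_u=r^{-n-2}$, a change of variables gives
\begin{equation}\label{w1}
\int w_u\lc r^{n+2},\qquad w_u*w_u\lc r^{n+2}w_u .
\end{equation}
In particular the $P_u$ are uniformly bounded on $L^q$ for $1\le q\le\infty$.

Fix a Schwartz function $\psi$ with spectrum in the unit ball and $|\psi|\ge1$
on $[-2,2]^{n+1}$. For a cube $Q$ with centre $z_Q=(x_Q,t_Q)$ and side $\ell$,
put $\psi_Q(z)=\psi((z-z_Q)/\ell)$. Let $\cQ$ be a tiling of $\R^{n+1}$ by a
grid of cubes of side $r$. From $|A_uz'|\lc|z'|/r$ we get
$w_u(z+z')\lc(1+|z'|/r)^{n+2}w_u(z)$. Together with \eqref{w1} this shows that,
for all $y\in\R^{n+1}$ and $Q\in\cQ$,
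\begin{equation}\label{w2}
\int|\psi_Q(z)|^2w_u(z-y)\,dz\lc r^{n+1}w_u(z_Q-y),\qquad
\sum_{Q'\in\cQ}w_u(z_{Q'}-y)\lc r .
\end{equation}

Now let $1\le K\le r$. If $|t|\ge R/K$, the points $(x+2tu)/r$ are
$2/K$-separated in $\R^n$ as $u$ varies. Hence
\begin{equation}\label{twopoints}
\sum_u w_u(x,t)\lc K^n\qquad\text{for }|t|\ge R/K .
\end{equation}
This is the statement that two distant points lie in few common tubes.

We sort the cubes $Q\in\cQ$ into time slabs of length $R/K$ by setting
$j(Q)=\lfloor Kt_Q/R\rfloor$. The next proposition distributes an $R$-family
among these slabs, in such a way that the part of the family which is not
assigned near a cube is small on that cube, on average.

\begin{proposition}\label{loc}
Let $F=(f_u)$ be an $R$-family, let $1\le K\le r$, and let $\nu_Q\ge0$ satisfy
$\sum_{Q\in\cQ}\nu_Q=1$. Then there are $R$-families $G^j=(g_u^j)$, $j\in\Z$,
with the same index set as $F$, such that
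\begin{equation}\label{near}
\sum_jX(G^j)\lc X(F)
\end{equation}
and
\begin{equation}\label{far}
\sum_{Q\in\cQ}\nu_Q^{1-2/p}\sum_u\big\|\psi_Q\,(f_u-g_u^{j(Q)})\big\|_2^2
\lc\big[R^\beta K^{2\beta}X(F)Y(F)\big]^{1/p}.
\end{equation}
\end{proposition}

\begin{proof}
For each $u$ and each $y\in\R^{n+1}$ define
\[
m_u(y)=\min_{j\in\Z}\ \sum_{Q:\,|j(Q)-j|\ge2}\nu_Q\,w_u(z_Q-y).
\]
The minimum exists, because the sum is at most the corresponding sum over all
$Q$ and tends to it as $|j|\to\infty$. Let $j_u(y)$ be the first minimizer in
the list $0,1,-1,2,-2,\dots$. This is a measurable function of $y$. Put
\[
g_u^j=P_u\big(f_u\one_{\{|j_u-j|\le1\}}\big),\qquad\text{so that}\qquad
f_u-g_u^j=P_u\big(f_u\one_{\{|j_u-j|\ge2\}}\big).
\]
Each $y$ lies in three of the sets $\{|j_u-j|\le1\}$, and \eqref{near} follows.

We next estimate $m_u$. Testing the minimum with $j=j(Q')$ for each $Q'$ gives
\[
m_u(y)^2\le\sum_{Q'}\nu_{Q'}w_u(z_{Q'}-y)\,m_u(y)
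\le\sum_{|j(Q)-j(Q')|\ge2}\nu_Q\nu_{Q'}\,w_u(z_Q-y)\,w_u(z_{Q'}-y).
\]
In the last sum $|t_Q-t_{Q'}|\ge R/K$. Integrate in $y$ and sum in $u$. By
\eqref{w1} and \eqref{twopoints},
\begin{equation}\label{m}
\sum_u\int m_u^2\lc r^{n+2}\sum_{|j(Q)-j(Q')|\ge2}\nu_Q\nu_{Q'}
\sum_uw_u(z_Q-z_{Q'})\lc r^{n+2}K^n .
\end{equation}

The Cauchy--Schwarz inequality gives $|P_uh|^2\lc r^{-n-2}\,w_u*|h|^2$. So the
first bound in \eqref{w2} implies
\[
\big\|\psi_Q(f_u-g_u^{j(Q)})\big\|_2^2\lc
r^{-1}\int_{\{y:\,|j_u(y)-j(Q)|\ge2\}}|f_u(y)|^2\,w_u(z_Q-y)\,dy .
\]
By H\"older's inequality, the choice of $j_u(y)$, and the second bound in
\eqref{w2},
\[
\sum_{Q:\,|j(Q)-j_u(y)|\ge2}\nu_Q^{1-2/p}\,w_u(z_Q-y)\lc
r^{2/p}\,m_u(y)^{1-2/p}.
\]
Therefore the left side of \eqref{far} is at most a constant times
\[
r^{\frac2p-1}\sum_u\int|f_u|\cdot|f_u|\cdot m_u^{1-\frac2p}
\le r^{\frac2p-1}\,X(F)^{\frac1p}\,Y(F)^{\frac1p}
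\Big(\sum_u\int m_u^2\Big)^{\frac12-\frac1p},
\]
where we used H\"older's inequality with
$\frac1p+\frac12+(\frac12-\frac1p)=1$. By \eqref{m}, the factor multiplying
$(X(F)Y(F))^{1/p}$ is $\lc(rK)^{n(1/2-1/p)}=(R^\beta K^{2\beta})^{1/p}$.
\end{proof}

\section{The sharp estimate for paraboloids}\label{three}

\begin{theorem}\label{parab}
Every $R$-family $F=(f_u)$ satisfies
$\|\sum_uf_u\|_p^p\leps R^{2\beta-1}X(F)$.
\end{theorem}

Let $\gamma$ be the infimum of the numbers $s$ such that
$\|\sum_uf_u\|_p^p\lc R^sX(F)$ for all $R\ge1$ and all $R$-families. There are
$O(R^{n/2})$ indices, so $\gamma$ is finite. By definition,
\begin{equation}\label{gamma}
\Big\|\sum_uf_u\Big\|_p^p\leps R^\gamma X(F).
\end{equation}
Throughout this section we assume, for a contradiction, that
\[
\Delta:=\gamma-(2\beta-1)>0 .
\]

For $1\le\rho\le R$, partition $\R^n$ into a grid of cubes $\sigma$ of side
$\rho^{-1/2}$ and write $f_\sigma=\sum_{u\in\sigma}f_u$, omitting the cubes
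that contain no index. If $\chi$ is a bounded function with spectrum in the
ball of radius $1/\rho$ about the origin, then $(\chi f_\sigma)_\sigma$,
indexed by the centres of the cubes, is a $\rho$-family. We begin with two
standard consequences of \eqref{gamma}.

\begin{lemma}\label{standard}
Let $F=(f_u)$ be an $R$-family and $f=\sum_uf_u$.

{\rm(i)} For the cubes $\sigma$ of side $r^{-1/2}$ we have
$\sum_\sigma\|f_\sigma\|_p^p\leps r^\gamma X(F)$.

{\rm(ii)} If $1\le K\le r$ and $S=\{(x,t):|t-t_0|\le2R/K\}$, then
$\|f\|_{L^p(S)}^p\leps R^\gamma K^{-\Delta}X(F)$.
\end{lemma}

\begin{proof}
An invertible affine change of the frequency variables multiplies all $L^p$
norms by the same factor. If $v$ is the centre of $\sigma$, the map
\[
(\xi,\eta)\mapsto\big(r^{1/2}(\xi-v),\ r(\eta-2v\cdot\xi+|v|^2)\big)
\]
multiplies $\eta-|\xi|^2$ by $r$ and turns $(f_u)_{u\in\sigma}$ into an
$r$-family. So (i) follows from \eqref{gamma}.

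For (ii), let $\rho=R/K$ and $\chi(x,t)=\psi(0,(t-t_0)/\rho)$. A cube $\sigma$
of side $\rho^{-1/2}$ contains $O(K^{n/2})$ indices. Consider the operator
\[
(h_u)_{u\in\sigma}\mapsto\chi h,\qquad h=\sum_{u\in\sigma}P_uh_u .
\]
Its norm from $\ell^\infty(L^\infty)$ to $L^\infty$ is $O(K^{n/2})$. For each
$\xi$, the function $\widehat h(\xi,\cdot)$ is supported in an interval of
length $O(1/R)$. Hence Plancherel's theorem and the Cauchy--Schwarz inequality
give $\sup_t\|h(\cdot,t)\|_2^2\lc R^{-1}\|h\|_2^2$. The multipliers of the
$P_u$ have boundedly overlapping supports, so
\[
\|\chi h\|_2^2\lc\rho R^{-1}\|h\|_2^2\lc K^{-1}\sum_{u\in\sigma}\|h_u\|_2^2 .
\]
Interpolating and taking $h_u=f_u$, we get
$\|\chi f_\sigma\|_p^p\lc K^{2\beta-1}\sum_{u\in\sigma}\|f_u\|_p^p$. Now apply
\eqref{gamma} to the $\rho$-family $(\chi f_\sigma)$. Since $|\chi|\ge1$ on $S$
and $\rho^\gamma K^{2\beta-1}=R^\gamma K^{-\Delta}$, this proves (ii).
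\end{proof}

The iteration runs on the following statement.

\medskip
\noindent{\bf Hypothesis $\cH(b)$.} {\it There is $\kappa>0$ such that, for all
$R\ge1$ and all $R$-families $F=(f_u)$,
\[
\Big\|\sum_uf_u\Big\|_p^p\lc R^{\gamma-\kappa}X(F)+R^{b}\,Y(F).
\]}

\begin{proposition}\label{step}
For every $b\in\R$, $\cH(b)$ implies $\cH(b-\Delta/2)$.
\end{proposition}

\begin{proof}
Fix $0<\theta\le1/2$ with $2\beta\theta\le\Delta/4$. Let $F$ be an $R$-family,
and write $f=\sum_uf_u$, $X=X(F)$, $Y=Y(F)$. We may assume that $Y<\infty$ and,
by homogeneity, that $\|f\|_p=1$. Apply Proposition \ref{loc} with
\[
K=R^\theta,\qquad\nu_Q=\int_Q|f|^p ,
\]
and put $g^j=\sum_ug_u^j$. For $Q\in\cQ$ form the $r$-family
\[
H^Q=\big(\psi_Q\,(f_\sigma-g_\sigma^{j(Q)})\big)_\sigma ,
\]
where the cubes $\sigma$ have side $r^{-1/2}$. The sum of this family is
$\psi_Q(f-g^{j(Q)})$, and $|\psi_Q|\ge1$ on $Q$. So $\cH(b)$, used at scale
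$r$, gives
\begin{equation}\label{cube}
\nu_Q\lc E_Q+r^b\,Y(H^Q),\qquad
E_Q:=\|g^{j(Q)}\|_{L^p(Q)}^p+r^{\gamma-\kappa}X(H^Q).
\end{equation}

We first sum the terms $E_Q$. Since $r\le R/K$, the cubes with $j(Q)=j$ lie in
the slab $|t-jR/K|\le2R/K$. Lemma \ref{standard}(ii) and \eqref{near} yield
\[
\sum_Q\|g^{j(Q)}\|_{L^p(Q)}^p\leps R^\gamma K^{-\Delta}\sum_jX(G^j)
\lc R^{\gamma-\theta\Delta}X .
\]
Since $\sum_Q|\psi_Q|^p\lc1$, Lemma \ref{standard}(i) and \eqref{near} yield
\[
\sum_QX(H^Q)\lc\sum_\sigma\|f_\sigma\|_p^p
+\sum_j\sum_\sigma\|g_\sigma^j\|_p^p\leps r^\gamma X .
\]
Thus
\begin{equation}\label{E}
\sum_QE_Q\leps\big(R^{\gamma-\theta\Delta}+R^{\gamma-\kappa/2}\big)X .
\end{equation}

For the other term in \eqref{cube}, note that $\psi_Q(f_u-g_u^{j(Q)})$ has
spectrum in $\{|\xi-u|\lc1/r\}$, and these sets have bounded overlap. Hence
\[
Y(H^Q)^{2/p}\lc\sum_u\big\|\psi_Q(f_u-g_u^{j(Q)})\big\|_2^2 .
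\]
By \eqref{cube}, each $Q$ satisfies $\nu_Q\lc E_Q$ or $\nu_Q\lc r^bY(H^Q)$. In
the second case $\nu_Q\lc\nu_Q^{1-2/p}R^{b/p}Y(H^Q)^{2/p}$. Summing over $Q$
and using \eqref{far}, we obtain
\[
1\lc\sum_QE_Q+\big[R^{b+\beta}K^{2\beta}XY\big]^{1/p}.
\]
One of the two terms on the right is bounded below by a positive constant, so
the inequality remains true with the power $1/p$ replaced by $1/2$.

Now we use the condition on $p$, in the form
$\beta\le2\beta-1=\gamma-\Delta$. Together with $K^{2\beta}\le R^{\Delta/4}$ it
gives
\[
\big[R^{b+\beta}K^{2\beta}XY\big]^{1/2}
\le\big[R^{\gamma-\Delta/4}X\cdot R^{b-\Delta/2}Y\big]^{1/2}
\le R^{\gamma-\Delta/4}X+R^{b-\Delta/2}Y .
\]
In view of \eqref{E}, $\cH(b-\Delta/2)$ holds with any positive number smaller
than $\min\{\theta\Delta,\kappa/2,\Delta/4\}$ in place of $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parab}]
The spectrum of $f=\sum_uf_u$ lies in a fixed ball. Young's inequality and
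Plancherel's theorem therefore give $\|f\|_p^p\lc\|f\|_2^p\lc Y(F)$, so
$\cH(0)$ holds. Let $D=(\frac{3n}2+1)(\frac p2-1)$. After finitely many
applications of Proposition \ref{step} we have $\cH(b)$ for some $b\le-D$.

Tile $\R^{n+1}$ by cubes $B$ of side $R$. Each $F_B=(\psi_Bf_u)_u$ is an
$R$-family. There are $O(R^{n/2})$ indices and $\int|\psi_B|^2\lc R^{n+1}$, so
H\"older's inequality gives
\[
Y(F_B)\lc R^D\sum_u\int|\psi_B|^2|f_u|^p .
\]
Apply $\cH(b)$ to each $F_B$ and sum over $B$:
\[
\|f\|_p^p\le\sum_B\|\psi_Bf\|_p^p\lc\big(R^{\gamma-\kappa}+1\big)X(F).
\]
Since $\gamma>2\beta-1>0$, this contradicts the definition of $\gamma$. Hence
$\gamma\le2\beta-1$, and the theorem follows from \eqref{gamma}.
\end{proof}

\noindent{\it Remark.} Sections \ref{two} and \ref{three} apply to any
nondegenerate quadratic form $q(\xi)$ in place of $|\xi|^2$, with $\nabla q(u)$
in place of $2u$. This recovers the $\ell^p$ inequality of \cite{BD3} for
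hyperbolic paraboloids. The stronger $\ell^2$ inequality of \cite{BD1} fails
for those surfaces, and we do not claim a new proof of it.

\section{Proofs of Theorems \ref{cone} and \ref{sphere}}\label{four}

\begin{proof}[Proof of Theorem \ref{cone}]
There are $O(\delta^{-n/2})$ plates. The triangle inequality therefore settles
the case $p=\infty$, as well as the case where $\delta$ is bounded below. Let
$p<\infty$, fix an integer $m\ge1$, and take $\delta$ so small that
$N=\lfloor\delta^{-1/(2m)}\rfloor$ is large. Then
$\sqrt\delta\le N^{-m}\le2^m\sqrt\delta$.

After splitting the sum in two and reflecting, we may assume that each
$\omega_k=(\omega_k',\omega_{k,d})$ has $\omega_{k,d}\ge0$. The stereographic
projections $u_k=\omega_k'/(1+\omega_{k,d})$ lie in the unit ball of $\R^n$ and
have mutual distances $\gtrsim\sqrt\delta$. Write $\xi=(\zeta,\xi_d)$,
$\lambda=\tau+\xi_d$ and $\eta=\tau-\xi_d$. On $\Pi_k^{(\delta)}$ we have
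$\xi=\tau\omega_k+O(\sqrt\delta)$ and
$\lambda\eta-|\zeta|^2=\tau^2-|\xi|^2=O(\delta)$. So on the spectrum of $f_k$
we have $1/2\le\lambda\le5$ and
\begin{equation}\label{plate}
|\zeta-\lambda u_k|\lc\sqrt\delta,\qquad
\big|\eta-|\zeta|^2/\lambda\big|\lc\delta .
\end{equation}

Use a smooth partition of unity in $\lambda$ to cut each $f_k$ into $O(N^2)$
pieces, with $\lambda$ confined to intervals of length $O(N^{-2})$. The
corresponding multipliers are uniformly bounded on $L^p$. We treat one interval
at a time and apply an isotropic dilation, which preserves \eqref{plate}. Thus,
at the cost of a factor $O(N^2)$ in \eqref{Wp}, we may assume that
$|\lambda-1|\lc N^{-2}$ on all the spectra.

For $0\le i\le m$ let $\cD_i$ be the partition of $\R^n$ into the half-open
cubes of the grid $N^{-i}\Z^n$, and put $f_\sigma=\sum_{u_k\in\sigma}f_k$. We
claim that, for $i<m$ and $\sigma\in\cD_i$,
\begin{equation}\label{onestep}
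\|f_\sigma\|_p^p\le C_\eps N^{2p(\alpha(p)+\eps)}
\sum_{\sigma'\in\cD_{i+1},\ \sigma'\subset\sigma}\|f_{\sigma'}\|_p^p .
\end{equation}
Let $\sigma$ have centre $v$ and side $\ell=N^{-i}$, so that
$\sqrt\delta/\ell\le1/N$. Keep $\lambda$ and make the linear change of
variables
\[
\tilde\zeta=\frac{\zeta-\lambda v}{\ell},\qquad
\tilde\eta=\frac{\eta-2v\cdot\zeta+\lambda|v|^2}{\ell^2}.
\]
Then $\tilde\eta-|\tilde\zeta|^2/\lambda=\ell^{-2}(\eta-|\zeta|^2/\lambda)$. If
$\sigma'\subset\sigma$ has centre $v'$, then \eqref{plate} and
$|\lambda-1|\lc N^{-2}$ show that on the spectrum of $f_{\sigma'}$
\[
\Big|\tilde\zeta-\frac{v'-v}{\ell}\Big|\lc N^{-1},\qquad
\big|\tilde\eta-|\tilde\zeta|^2\big|\lc N^{-2}.
\]
The points $(v'-v)/\ell$ are bounded and $1/N$-separated. Hence, for almost
every value of the variable dual to $\lambda$, the transformed functions
$f_{\sigma'}$ form an $N^2$-family, with a constant independent of $\sigma$,
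$i$ and $\delta$. Theorem \ref{parab} and integration in that variable give
\eqref{onestep}, because $2\beta-1=p\alpha(p)$.

Only $O(1)$ cubes of $\cD_0$ contain a point $u_k$, and each cube of $\cD_m$
contains $O_m(1)$ of these points. Apply \eqref{onestep} for $i=0,\dots,m-1$
and restore the factor $N^2$. For the original functions we obtain
\[
\Big\|\sum_kf_k\Big\|_p
\le C_{m,\eps}\,N^{2+2m(\alpha(p)+\eps)}\Big(\sum_k\|f_k\|_p^p\Big)^{1/p}
\le C_{m,\eps}\,\delta^{-\alpha(p)-\eps-1/m}\Big(\sum_k\|f_k\|_p^p\Big)^{1/p}.
\]
Since $m$ and $\eps$ are arbitrary, this proves \eqref{Wp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
Choose a nonzero Schwartz function $\varphi$ on $\R$ with spectrum in
$[1,1+\delta]$. The function $\varphi(t)f_k(x)$ has spectrum in the plate
$\Pi_k^{(\delta)}$ defined with $c+1$ in place of $c$. Apply Theorem \ref{cone}
to these functions and divide by $\|\varphi\|_p$.
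\end{proof}

\end{document}
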